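\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\fg{\mathfrak g}
\def\fn{\mathfrak n}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\id{{\rm I}}
\def\eps{\varepsilon}
\def\vol{{\rm vol}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Quasiregular ellipticity and the Rumin complex\\ on Carnot groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

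\begin{abstract}
Let $G$ be any Carnot group, and let $M$ be a closed sub-Riemannian manifold modelled on $G$ which receives a non-constant quasiregular map from $G$. We prove that the fundamental group of $M$ is virtually nilpotent and that its asymptotic cone is a quotient of $G$. We also bound the Betti numbers of $M$ by the ranks of the Rumin complex of $G$. The bound holds in each degree where Rumin forms have a single weight, and in all degrees when $M$ is aspherical. The case of the Engel group is worked out in detail.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a Carnot group $G$, the complex introduced by M. Rumin \cite{Rumin1994,Rumin1999} replaces the exterior algebra with a smaller space, the cohomology $H^\bullet(\fg)$ of the Lie algebra. V. Fischer and F. Tripaldi \cite{FT} have given a second construction of this complex, with a view to its use on more general sub-Riemannian manifolds. Here we use the Rumin complex of $G$ to restrict the topology of the closed manifolds which receive a quasiregular map from $G$.

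\smallskip

We make no assumption on the step or on the structure of $G$. The target $M$ is a closed equiregular sub-Riemannian manifold whose tangent cones are isomorphic to $G$. It need not be locally isomorphic to $G$. We obtain two results, neither of which depends on the distortion of the map.
\begin{itemize}
\item A finite index subgroup of $\pi_1(M)$ is a lattice in a nilpotent Lie group $N$, and the Carnot algebra $\gr\fn$ is a graded quotient of $\fg$ (Theorem \ref{thm_pi1}).
\item In each degree $k$ where $H^k(\fg)$ has a single weight, $H^k(M;\bR)$ embeds in $H^k(\fg)$, so the Betti number $b_k(M)$ is at most the rank of the bundle of Rumin $k$-forms. Cup products are constrained as well, including some whose factors lie in other degrees (Theorem \ref{thm_coh}).
\end{itemize}
If $M$ is aspherical, the first result gives $\gr\fn\cong\fg$, and the Betti bound follows in every degree. Both results are optimal whenever $G$ has a lattice $\Gamma$, as the covering $G\to\Gamma\backslash G$ shows. We do not prove the Betti bound for non-aspherical targets in the degrees where several weights occur, see Remark \ref{rem_mixed}.

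For $G=\bR^n$, these questions go back to M. Gromov and S. Rickman. N. Varopoulos showed that $\pi_1(M)$ grows at most like $r^n$ \cite[Chapter X]{VSC}, and this group is now known to be virtually abelian, see \cite{MP}. M. Bonk and J. Heinonen \cite{BH} bounded the Betti numbers in terms of the distortion. E. Prywes \cite{Prywes} found the sharp bound $\binom nk$, and S. Heikkil\"a and P. Pankka \cite{HP} embedded the cohomology algebra in $\bigwedge^\bullet\bR^n$. In the sub-Riemannian setting, K. F\"assler, A. Lukyanenko and J. Tyson \cite{FLT} proved the growth bound for the three-dimensional Heisenberg group, also for open targets. P. Pansu and F. Tripaldi \cite{PT} have recently used Rumin forms of higher degree to obstruct quasiconformal homeomorphisms of contact manifolds. For the action of Lipschitz maps on the cohomology of nilpotent groups, see \cite{AY}.

Our proofs combine several known ideas. The passage to weak limits of rescaled pullbacks comes from \cite{Prywes,HP}. Regularisation by centres of mass is modelled on the work of B. Kleiner, S. M\"uller and X. Xie \cite{KMX}. Lemma \ref{lem_comp} is a relative of the div-curl theorem of \cite{BFTT}. Differentiating a blow-down to study a fundamental group was done for maps of bounded length distortion in \cite{LDP}.

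One difficulty in arbitrary step is that a primitive of a Rumin form may have several weights, and the Pansu differential does not control all the components of its pullback. We avoid the Pansu pullback altogether. Instead, we regularise the map at a variable scale, namely the scale at which it starts to cover a definite part of $M$. Every form on $M$ can then be pulled back, and all components of weight less than the homogeneous dimension satisfy the expected integral bounds.

\smallskip

Section \ref{sec_rumin} recalls the Rumin complex and proves an estimate for products of closed forms. Section \ref{sec_qr} constructs the regularisation. The two main theorems are stated and proved in Sections \ref{sec_coh} and \ref{sec_pi1}. In Section \ref{sec_engel}, we apply them to Engel manifolds.

\section{The Rumin complex of a Carnot group $G$}
\label{sec_rumin}

This section fixes our notation and contains the analysis on $G$ which does not involve any map.

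\subsection{Weights}

Let $G$ be a Carnot group of dimension $n\ge2$, with stratified Lie algebra $\fg=\fg_1\oplus\dots\oplus\fg_s$, dilations $\delta_r$ and homogeneous dimension $Q=\sum_j j\dim\fg_j$. We write $B(x,r)$ for the open Carnot-Carath\'eodory balls, and $B_r$ for those centred at the identity.

We fix a basis $X_1,\dots,X_n$ of left-invariant vector fields with $X_i\in\fg_{\upsilon_i}$, and denote the dual basis by $\theta^1,\dots,\theta^n$. The form $\theta^I=\theta^{i_1}\wedge\dots\wedge\theta^{i_k}$ has weight $[I]=\upsilon_{i_1}+\dots+\upsilon_{i_k}$. The form $\vol=\theta^1\wedge\dots\wedge\theta^n$ gives the orientation and the Haar measure.

We denote by $X^J$ a product of $|J|$ of the fields $X_i$ lying in $\fg_1$. For a smooth form $\alpha=\sum_I\alpha_I\theta^I$ and an integer $v\geq0$, we define the function
$$
|\alpha|_v:=\sum_{[I]+|J|=v}|X^J\alpha_I| .
$$
The Leibniz rule gives $|\alpha\wedge\beta|_v\le C\sum_{u\le v}|\alpha|_u|\beta|_{v-u}$.

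\subsection{The projections $\Pi_0$ and $\Pi_E$}

Let $d_0$ be the Chevalley-Eilenberg differential, $d_0^{-1}$ its partial inverse, and $\Pi_0$ the orthogonal projection onto $E_0=\ker d_0\cap\ker d_0^t\cong H^\bullet(\fg)$. The sections of $E_0$ are the \emph{Rumin forms}. Set
$$
T:=\big(\id+d_0^{-1}(d-d_0)\big)^{-1}d_0^{-1},
\qquad
\Pi_E:=\id-dT-Td .
$$
We will use the following properties \cite{Rumin1999}, \cite[Sections 2--4]{FT}.
\begin{itemize}
\item[1.] $T$ and $\Pi_E$ are differential operators, $d\Pi_E=\Pi_Ed$, and $\Pi_E\Pi_0\Pi_E=\Pi_E$.
\item[2.] $\Pi_0$ preserves weights and $\Pi_E-\Pi_0$ strictly increases them. In degrees $0$ and $n$, both projections are the identity.
\item[3.] The wedge product pairs the part of weight $w$ of $E_0^k$ perfectly with the part of weight $Q-w$ of $E_0^{n-k}$.
\end{itemize}
A Rumin form $\alpha_0$ is \emph{closed} when $d\Pi_E\alpha_0=0$. This is equivalent to $d_c\alpha_0=0$ for the Rumin differential $d_c$.

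The operators $d,T,\Pi_0,\Pi_E$ are left-invariant and commute with the pullback by dilations. Hence the entry from $\theta^I$ to $\theta^{I'}$ of each of them is a combination of the $X^J$ with $|J|=[I']-[I]$. It follows that
\begin{equation}
\label{eq_hom}
|P\alpha|_v\le C_v|\alpha|_v\qquad\text{for } P=d,\ T,\ \Pi_0,\ \Pi_E .
\end{equation}

\begin{definition}
We denote by $w_k$ the largest weight occurring in $E_0^k$. The degree $k$ is \emph{pure} when no other weight occurs in $E_0^k$.
\end{definition}

By property 3, we have $w_k+w_{n-k}\geq Q$. Equality holds exactly when $k$ is pure, and then $n-k$ is pure too.

\begin{ex}
\label{ex_pure}
The degrees $0,1,n-1,n$ are always pure. The degrees $2$ and $n-2$ are pure when $\fg$ is presented by relations of a single length, for instance when it is free nilpotent or quadratically presented. All degrees are pure for abelian groups, for Heisenberg groups, and for the Cartan group, which is free of rank 2 and step 3 and has $(w_k)=(0,1,4,6,9,10)$. In these last three cases, $w_k+w_l\le w_{k+l}$ for all $k+l\le n$.
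\end{ex}

\subsection{Products of closed forms}

Fix a non-negative $\chi\in C_c^\infty(B_1)$ of integral one. With $R_y$ the right translation by $y$, set
$$
S_t\alpha:=\int R_{\delta_ty}^*\alpha\ \chi(y)\,dy,
\qquad
H_t\alpha:=\int R_{\delta_ty}^*\big(\iota_{\delta_tY(y)}\alpha\big)\,\chi(y)\,dy .
$$
Here $Y(y)\in\fg$ is the left logarithmic derivative of $t\mapsto\delta_ty$ at $t=1$. When $\alpha$ is smooth and closed, Cartan's formula gives
\begin{equation}
\label{eq_homotopy}
S_\sigma\alpha-\alpha=\int_0^\sigma dH_t\alpha\ \frac{dt}t .
\end{equation}

\begin{lemma}
\label{lem_comp}
Let $k,l\geq1$ and let $W$ be an integer with $w_k+w_l\le W\le Q$. Let $\eta$ be a smooth $(n-k-l)$-form with compact support in $B_2$, such that $d\eta$ only has weights greater than $Q-W$. Let $\alpha_0,\beta_0$ be smooth closed Rumin forms of degrees $k,l$ on $B_{5/2}$, and put $\alpha=\Pi_E\alpha_0$ and $\beta=\Pi_E\beta_0$. Then, for $0<\sigma\le1/2$,
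$$
\Big|\int(\alpha-S_\sigma\alpha)\wedge\beta\wedge\eta\Big|
\le C_\eta\,\sigma\sum_{\substack{v,v'\geq1\\ v+v'\le W}}
\big\||\alpha_0|_v\big\|_{L^{W/v}(B_{5/2})}\,
\big\||\beta_0|_{v'}\big\|_{L^{W/v'}(B_{5/2})} .
$$
\end{lemma}

\begin{proof}
By \eqref{eq_homotopy} and Stokes' formula, it suffices to bound $\int H_t\alpha\wedge\beta\wedge d\eta$ by $C_\eta t$ times the sum.

We write $\cA_t$ for any operator of the form $\cA_tu(x)=\int u(x\,\delta_ty)\phi(y)\,dy$, with $\phi\in C^\infty_c(B_1)$ independent of $t$. These operators are bounded on every $L^p$, uniformly in $t$. For $X\in\fg_1$, both $tX\cA_t$ and $t\cA_tX$ are again of this form.

Contraction lowers weights strictly, and right translations do not raise them. So each coefficient of weight $u$ of $H_t\alpha$ is a sum of terms $t^{[I]-u}\cA_t\alpha_I$ with $[I]>u$. Expanding $\Pi_E$, we see that $\int H_t\alpha\wedge\beta\wedge d\eta$ is a finite sum of terms
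\begin{equation}
\label{eq_term}
t^{m}\int\cA_t(X^J\alpha_{0,I})\ X^{J'}\beta_{0,I'}\ \zeta ,
\end{equation}
where $\zeta\in C_c^\infty(B_2)$ depends only on $\eta$. Put $v=[I]+|J|$ and $v'=[I']+|J'|$. Then $m=v-u\geq1$, and the assumption on $d\eta$ forces $u+v'\le W-1$. Thus
\begin{equation}
\label{eq_m}
m\geq\max(1,\ v+v'-W+1).
\end{equation}

Suppose that $v+v'>W$. As $[I]+[I']\le w_k+w_l\le W$, one of $J,J'$ is non-empty. We either absorb one derivative of $X^J$ in $\cA_t$, or integrate one derivative of $X^{J'}$ by parts. This produces terms of the form \eqref{eq_term} in which $v+v'$ has dropped by one and $m$ has dropped by at most one. They still satisfy \eqref{eq_m}. After finitely many steps, all terms have $v+v'\le W$ and $m\geq1$, and H\"older's inequality concludes the proof.
\end{proof}

\section{Quasiregular maps and their regularisation}
\label{sec_qr}

We now introduce the target and the map, and replace the map with a smooth one. Constants may depend on $G$, $M$, the distortion $K$, and any forms or test functions that have been fixed. They never depend on the map.

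\subsection{The target $M$}

Let $M$ be a closed, connected, oriented $n$-manifold with an equiregular sub-Riemannian structure. We assume that $M$ is \emph{modelled on $G$}, meaning that the graded nilpotent Lie algebra of the distribution is isomorphic to $\fg$ at every point. Distances on $M$ are Carnot-Carath\'eodory distances. We fix a positive smooth $n$-form $\omega_M$ of integral one and call $\mu$ the associated measure. Cohomology has real coefficients.

Choose a splitting $TM=V_1\oplus\dots\oplus V_s$ of the flag of the distribution, a connection $\nabla$ preserving each $V_j$, and finitely many local frames $(Y_i)$ covering $M$, with $Y_i$ tangent to $V_{\upsilon_i}$. A form on $M$ has \emph{weight at least $w$} when it vanishes on $(Y_{i_1},\dots,Y_{i_k})$ whenever $[I]<w$.

\begin{lemma}
\label{lem_rep}
If $k$ is pure, every class in $H^k(M)$ has a smooth representative of weight at least $w_k$.
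\end{lemma}

\begin{proof}
The exterior derivative preserves the filtration by weights. On the associated graded bundle it induces the fibrewise Chevalley-Eilenberg differential $d_0$, which has constant rank. Let $\omega$ be closed and of weight at least $v$, with $v<w_k$. Its part of weight $v$ is $d_0$-closed. By purity, this part equals $d_0\beta$ for a smooth form $\beta$ of weight $v$. Then $\omega-d\beta$ has weight at least $v+1$, and we iterate.
\end{proof}

For $y\in M$ and $0<\varrho\le1$, the \emph{$\varrho$-chart} at $y$ is the map
$$
a\longmapsto\exp\Big(\sum_ia_i\varrho^{\upsilon_i}Y_i\Big)(y),
$$
defined on a small fixed ball of $\bR^n$. The following facts hold uniformly in $y$ and $\varrho$ \cite{NSW}. In the $\varrho$-chart, the frame $(\varrho^{\upsilon_i}Y_i)$ and its dual frame are bounded in $C^\infty$. The image of a fixed small cube, which we call a \emph{box}, contains $B(y,c\varrho)$ and is contained in $B(y,C\varrho)$. Since $n\geq2$, the complement of a closed box is connected.

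Two consequences will be used. First, a smooth form of weight at least $w$ is $O(\varrho^w)$ in $C^\infty$ in the $\varrho$-charts. Second, since $\nabla$ preserves the $V_j$, its Christoffel symbols are bounded in $C^\infty$ in these charts.

\subsection{Quasiregular maps}

Let $f:G\to M$ be continuous, discrete, open and sense-preserving, with local index $i(x)\geq1$. The pullback of $\mu$ is the Radon measure
$$
\nu(A):=\int_M\ \sum_{x\in A\cap f^{-1}(y)}i(x)\ d\mu(y).
$$
It has no atoms. When $A$ is open and bounded and $y\notin f(\partial A)$, the sum equals the degree $\deg(f,A,y)$.

\begin{definition}
Such a map is \emph{$K$-quasiregular} when it belongs to the Sobolev space $N^{1,Q}_{\rm loc}(G,M)$ and its minimal weak upper gradient $g$ satisfies $g^Q\,dx\le K\nu$.
\end{definition}

This is the usual analytic definition, with constant maps excluded. Its relation to the metric definitions is discussed in \cite{GW,GNWX}. We put $e(x,r):=\int_{B(x,r)}g^Q$. Precomposing $f$ with a translation or a dilation does not change $K$.

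\begin{lemma}
\label{lem_osc}
There is $\eps>0$ such that $\nu(B(x,6r))\le\eps$ implies $\diam f(B(x,r))\le C\,e(x,6r)^{1/Q}$.
\end{lemma}

\begin{proof}
We first follow the proof of the Sobolev embedding on spheres \cite[Section 7]{HK}. Embed $M$ isometrically in $\ell^\infty$. By the Poincar\'e inequality for Banach-valued maps \cite[Chapters 8, 9]{HKST}, the mean oscillation of $f$ on any ball $B(z,t)$ is at most $Ce(z,t)^{1/Q}$.

Let $e=e(x,6r)$, and push the measure $g^Qdz$ on $B(x,6r)$ to the line by $d(x,\cdot)$. The weak type maximal inequality gives $\rho\in(r,2r)$ such that $(\rho-t,\rho+t)$ has mass at most $Cet/r$ for all $t>0$. Hence $e(z,t)\le Cet/r$ whenever $d(x,z)=\rho$ and $t\le4r$. Summing over the dyadic radii $t\le 4r$, we find that $f(z)$ lies within $Ce^{1/Q}$ of the mean of $f$ on $B(x,r)$.

Since $e\le K\eps$ is small, $f(\partial B(x,\rho))$ lies in a closed box $D$ with $\diam D\le Ce^{1/Q}$ and $\mu(D)\le1/2$. The degree of $f$ on $B(x,\rho)$ is constant on $M\setminus D$. If it were positive, we would have $\nu(B(x,\rho))\geq1/2$. So it is zero, and $f(B(x,\rho))\subset D$.
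\end{proof}

\begin{lemma}
\label{lem_finite}
If $\nu(G)<\infty$, then $\pi_1(M)$ is finite and $H^k(M)=0$ for $0<k<n$.
\end{lemma}

\begin{proof}
Let $U$ be the Euclidean unit ball in exponential coordinates. The connected set $\delta_R(\partial U)$ is covered by a fixed number of balls $B(x,cR)$ for which $B(x,6cR)$ misses $B_{cR}$. By Lemma \ref{lem_osc}, its image lies in a box $D_R$ whose diameter tends to $0$ as $R\to\infty$. For $R$ large, $f(\delta_RU)\not\subset D_R$. Attaching a ball which is mapped into $D_R$, we extend $f|_{\delta_RU}$ to a map $S^n\to M$ of positive degree.

This map is injective on cohomology. It also lifts to the universal cover of $M$, which must then be compact.
\end{proof}

For the rest of this section, we assume that $\nu(G)=\infty$.

\subsection{The regularised map $h$}

\subsubsection{Centres of mass}

Let $m$ be a probability measure on $M$ supported in $B(y,c\varrho)$, with $c$ a small constant. Its \emph{centre of mass} is the solution $b$ near $y$ of
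$$
\int(\exp^\nabla_b)^{-1}(z)\,dm(z)=0 .
$$
In the $\varrho$-chart we have $(\exp^\nabla_b)^{-1}(z)=z-b+O(|z-b|^2)$, with uniform $C^\infty$ bounds. So the implicit function theorem applies with constants independent of $y$ and $\varrho$. The solution does not depend on $\varrho$, because it is also the unique small solution in the $1$-chart.

We decrease $\eps$ once and for all. When $\nu(B(x,12t))\le\eps$, we let $F(x,t)$ be the centre of mass of the image of $\chi(y)dy$ under $y\mapsto f(x\,\delta_ty)$. By Lemma \ref{lem_osc} applied to $B(x,2t)$, we may use
$$
\varrho=C\,e(x,12t)^{1/Q}\le1
$$
for all parameters near $(x,t)$. Derivatives in the parameters fall only on $\chi$. Therefore:
\begin{equation}
\label{eq_F}
\begin{gathered}
\text{the derivatives of }(y,\tau)\mapsto F(x\,\delta_ty,\,t\tau)\text{ at }y=1_G,\ \tau=1\\
\text{are bounded, to every order, in the $\varrho$-chart at }f(x).
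\end{gathered}
\end{equation}
In particular, the coefficients of $F^*\omega_M$ in the frame $(t^{\upsilon_i}X_i,\ t\partial_t)$ are at most $Ce(x,12t)$.

\subsubsection{The scale $\lambda$}

The function
$$
\lambda_0(x):=\sup\{r:\nu(B(x,r))\le\eps\}
$$
is positive, finite and 1-Lipschitz. A Whitney partition of unity provides a smooth function $\lambda$ with
$$
c\lambda_0\le\lambda\le\lambda_0/100,\qquad |X^J\lambda|\le C_J\lambda^{1-|J|} .
$$
Note that $\lambda(z)$ is comparable to $\lambda(x)$ for $z\in B(x,12\lambda(x))$. For $0<\sigma\le1$, we set
$$
h_\sigma(x):=F(x,\sigma\lambda(x)),\qquad h:=h_1,\qquad q(x):=\frac{e(x,12\lambda(x))^{1/Q}}{\lambda(x)} .
$$
The maps $h_\sigma$ are smooth, and $h_\sigma\to f$ locally uniformly as $\sigma\to0$. The path $\sigma\mapsto h_\sigma(x)$ stays in the $1$-chart at $f(x)$. So $f$ and $h$ have lifts $\tilde f,\tilde h$ to the universal cover $\tilde M$ which are at distance at most $C$ from each other.

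\begin{proposition}
\label{prop_h}
\begin{enumerate}
\item For every smooth form $\omega$ on $M$, we have $|h^*\omega|_v\le C_v\lambda^{-v}$. If $\omega$ has weight at least $w$, then also $|h^*\omega|_w\le Cq^w$.
\item As $\sigma\to0$, the forms $h_\sigma^*\omega_M$ converge weakly to $\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq_F} and the bounds on $\lambda$, the map $y\mapsto h(x\,\delta_{\lambda(x)}y)$ has bounded derivatives at $1_G$ in the $\varrho$-chart, where $\varrho=C\lambda(x)q(x)\le1$. Undoing the dilation, we get $|h^*\omega|_v\le C_v\varrho^w\lambda^{-v}$ for $\omega$ of weight at least $w$. This shows Part (1).

In the same way, $|h_\sigma^*\omega_M|(x)$ is bounded by a multiple of the mean of $g^Q$ over $B(x,12\sigma\lambda(x))$. These averaging operators are uniformly bounded on $L^1$, by Fubini's theorem, and they converge to the identity on continuous functions. So the means converge to $g^Q$ in $L^1_{\rm loc}$, and the forms $h_\sigma^*\omega_M$ are locally uniformly integrable.

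Let $u\,\vol$ be a weak $L^1_{\rm loc}$ limit of these forms along a sequence $\sigma\to0$. Let $U$ be open and bounded, and let $\phi\in C(M)$ be supported away from $f(\partial U)$. For small $\sigma$, the maps $h_\sigma$ and $f$ have the same degree on $U$ over the support of $\phi$. Hence
$$
\int_U(\phi\circ h_\sigma)\,h_\sigma^*\omega_M=\int_M\phi\,\deg(f,U,\cdot)\,d\mu=\int_U\phi\circ f\,d\nu ,
$$
and in the limit $\int_U(\phi\circ f)u=\int_U\phi\circ f\,d\nu$. If $f(U)\cap f(\partial U)=\emptyset$, we let $\phi$ increase to $1$ off $f(\partial U)$ and obtain $\int_Uu=\nu(U)$.

The sets $U$ with this property are stable under finite intersections. They also form a basis of the topology. Indeed, by discreteness each $x$ has arbitrarily small neighbourhoods $V$ with $f(x)\notin f(\partial V)$, and we may take $U=V\cap f^{-1}(B(f(x),r))$ with $r$ small. Therefore $u\,dx=\nu$, which proves Part (2).
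\end{proof}

\subsection{Rescaling}
\label{subsec_rescale}

There are balls $B$ of arbitrarily large mass with $\nu(20B)\le C\nu(B)$. This is Rickman's hunting lemma, see \cite{BH}, and its proof is short. If a ball $B$ violates the inequality and $C$ is large, then some ball of half the radius, centred in $20B$, has mass at least $2\nu(B)$. The balls obtained by repeating this step stay in a compact set, so the process stops.

After translations and dilations, we obtain $K$-quasiregular maps $f_j:G\to M$ with
$$
\mathcal E_j:=\nu_j(B_1)\longrightarrow\infty,\qquad \nu_j(B_{20})\le C\mathcal E_j .
$$
We attach the index $j$ to the objects built from $f_j$, and omit it when no confusion can arise. We may assume that $\mathcal E_j\geq1$, so that $\lambda_0\le1+r$ on $B_r$. Passing to a subsequence, $\nu_j/\mathcal E_j$ converges weakly on $B_3$ to a measure $\bar\nu$, and $\bar\nu(B_2)\geq1$.

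\begin{lemma}
\label{lem_int}
For $0\le v<Q$ and $\psi\in C_c^\infty(B_3)$, we have
$$
\int_{B_3}\lambda_j^{-v}\le C\mathcal E_j^{v/Q},\qquad
\int_{B_3}q_j^Q\le C\mathcal E_j,\qquad
\frac1{\mathcal E_j}\int\psi\,h_j^*\omega_M\longrightarrow\int\psi\,d\bar\nu .
$$
\end{lemma}

\begin{proof}
If $\lambda_0(x)<t$, then $\nu(B(x,t))>\eps$. By Fubini's theorem, the set $\{\lambda_0<t\}\cap B_3$ has volume at most $C\min(1,t^Q\mathcal E)$. This gives the first bound. Fubini's theorem also gives $\int_{B_3}q^Q\le C\int_{B_4}g^Q$, hence the second.

For the limit, apply Stokes' formula to $\psi F^*\omega_M$ on the region $\{\sigma\lambda(x)\le t\le\lambda(x)\}$, and let $\sigma\to0$. By \eqref{eq_F} and Proposition \ref{prop_h}(2),
$$
\Big|\int\psi\,h^*\omega_M-\int\psi\,d\nu\Big|
\le C\int_{B_3}\int_0^{\lambda(x)}t^{-Q}e(x,12t)\,dt\,dx
\le C\int_{B_4}\lambda_0\,d\nu .
$$
For $0<t<1$, the set $\{\lambda_0>t\}\cap B_4$ is covered by $Ct^{-Q}$ balls of mass at most $\eps$. So the last integral is at most $Ct\mathcal E+Ct^{-Q}$. As $t$ is arbitrary, it is $o(\mathcal E)$.
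\end{proof}

\section{The cohomology of the target}
\label{sec_coh}

We can now state the first of our two main results.

\begin{theorem}
\label{thm_coh}
Let $M$ be a closed, connected, oriented sub-Riemannian manifold modelled on a Carnot group $G$ of dimension $n\geq 2$. Suppose that there is a quasiregular map $G\to M$. Then there is a linear map $\Phi:H^\bullet(M)\to H^\bullet(\fg)$, preserving degrees and the unit, such that:
\begin{itemize}
\item[i.] $\Phi$ is injective in every pure degree $k$, and so $b_k(M)\le\operatorname{rank}E_0^k$;
\item[ii.] $\Phi(a\cup b)=\Phi(a)\cup\Phi(b)$ for $a\in H^k(M)$ and $b\in H^l(M)$, whenever $k+l$ is pure and $w_k+w_l\le w_{k+l}$.
\end{itemize}
In particular, $H^k(M)\cup H^l(M)=0$ if $k+l$ is pure and $w_k+w_l<w_{k+l}$.
\end{theorem}

In point ii, the degrees $k$ and $l$ need not be pure. For the groups of Example \ref{ex_pure} whose degrees are all pure, $\Phi$ is an embedding of algebras.

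\subsection{The limit forms}
\label{subsec_limit}

Assume that $\nu(G)=\infty$, and consider the sequence of Section \ref{subsec_rescale}. Choose spaces $Z^k$ of smooth closed forms which project isomorphically onto $H^k(M)$, with $Z^n=\bR\omega_M$. By Lemma \ref{lem_rep}, we may assume that the forms in $Z^k$ have weight at least $w_k$ when $k$ is pure.

For $\omega\in Z^k$ with $0<k<n$, we define the closed Rumin forms
$$
\omega_j:=\mathcal E_j^{-w_k/Q}\ \Pi_0\Pi_Eh_j^*\omega .
$$
By \eqref{eq_hom}, Proposition \ref{prop_h} and Lemma \ref{lem_int}, they are bounded in $L^p(B_3)$ for $1<p<Q/w_k$. Their components of weight less than $w_k$ tend to zero in these spaces. When $k$ is pure, they are also bounded in $L^{Q/w_k}(B_3)$.

After passing to a subsequence, $\omega_j$ converges weakly in all these spaces, for every $\omega\in Z^k$. The limit $\bar\omega$ is a Rumin form of weight $w_k$. It is closed in the sense of distributions and depends linearly on $\omega$. In degree $n$, we set $\bar\omega_M:=\bar\nu$.

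\begin{proposition}
\label{prop_product}
Let $k,l\geq1$ be such that $k+l$ is pure and $w_k+w_l\le w_{k+l}$. Let $\omega\in Z^k$ and $\omega'\in Z^l$, and let $\omega''\in Z^{k+l}$ be cohomologous to $\omega\wedge\omega'$. Then, for every smooth Rumin $(n-k-l)$-form $\eta_0$ with compact support in $B_2$,
$$
\int\bar\omega''\wedge\eta_0=\int\bar\omega\wedge\bar\omega'\wedge\eta_0 .
$$
\end{proposition}

\begin{proof}
Put $W=w_{k+l}$ and $\eta=\Pi_E\eta_0$. The form $\eta_0$ has weight $Q-W$ and is $d_0$-closed. So $\eta-\eta_0$ and $d\eta=\Pi_Ed\eta_0$ only have weights greater than $Q-W$. Let
$$
\alpha=\Pi_Eh_j^*\omega,\qquad\beta=\Pi_Eh_j^*\omega',\qquad\gamma=\Pi_Eh_j^*\omega'' .
$$
Since $\gamma=\Pi_E\Pi_0\gamma$ and $k+l$ is pure, we have $\gamma\wedge\eta=\Pi_0\gamma\wedge\eta_0$. Hence $\mathcal E_j^{-W/Q}\int\gamma\wedge\eta$ tends to $\int\bar\omega''\wedge\eta_0$. When $k+l=n$, this is the last assertion of Lemma \ref{lem_int}.

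On closed forms, $\Pi_E=\id-dT$. Together with \eqref{eq_hom} and Proposition \ref{prop_h}, this shows that $\gamma-\alpha\wedge\beta=d\tau$ for a form $\tau$ with $|\tau|_v\le C_v\lambda^{-v}$. Only the components of $\tau$ of weight at most $W-1$ pair with $d\eta$. By Lemma \ref{lem_int}, $\int d\tau\wedge\eta=O(\mathcal E_j^{(W-1)/Q})$. Thus
\begin{equation}
\label{eq_first}
\int\bar\omega''\wedge\eta_0=\lim_j\ \mathcal E_j^{-W/Q}\int\alpha\wedge\beta\wedge\eta .
\end{equation}

We next apply Lemma \ref{lem_comp} to $\alpha_0=\Pi_0\alpha$ and $\beta_0=\Pi_0\beta$, and claim that the sum there is at most $C\mathcal E_j^{W/Q}$. If $W<Q$, this follows from
$$
\big\||\alpha_0|_v\big\|_{L^{W/v}}\le C\Big(\int_{B_3}\lambda^{-W}\Big)^{v/W}\le C\mathcal E_j^{v/Q}
$$
and the same bound for $\beta_0$. If $W=Q$, then $l=n-k$ and both $k$ and $l$ are pure. The only non-zero term has $(v,v')=(w_k,w_l)$, and we use $|\alpha_0|_{w_k}\le Cq^{w_k}$ and $|\beta_0|_{w_l}\le Cq^{w_l}$ instead. Consequently, uniformly in $j$,
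\begin{equation}
\label{eq_second}
\mathcal E_j^{-W/Q}\int\alpha\wedge\beta\wedge\eta
=\mathcal E_j^{(w_k+w_l-W)/Q}\,I_\sigma(\omega_j,\omega_j')+O(\sigma),
\end{equation}
where $I_\sigma(a,b):=\int S_\sigma\Pi_Ea\wedge\Pi_Eb\wedge\eta$. For fixed $\sigma$, the bilinear form $I_\sigma$ has a smooth compactly supported kernel. Therefore $I_\sigma(\omega_j,\omega'_j)\to I_\sigma(\bar\omega,\bar\omega')$.

If $w_k+w_l<W$, then \eqref{eq_first} and \eqref{eq_second} give $\int\bar\omega''\wedge\eta_0=0$. The form $\bar\omega\wedge\bar\omega'\wedge\eta_0$ vanishes too, being an $n$-form of weight less than $Q$.

If $w_k+w_l=W$, they give $\int\bar\omega''\wedge\eta_0=I_\sigma(\bar\omega,\bar\omega')+O(\sigma)$. For smooth closed Rumin forms $a,b$ of weights $w_k,w_l$, Lemma \ref{lem_comp} reads
$$
\Big|\int a\wedge b\wedge\eta_0-I_\sigma(a,b)\Big|\le C\sigma\|a\|_{L^{W/w_k}}\|b\|_{L^{W/w_l}} .
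$$
Averaging over small left translations preserves closedness, so this inequality extends to the pair $(\bar\omega,\bar\omega')$. We conclude by letting $\sigma\to0$.
\end{proof}

\begin{corollary}
\label{cor_inj}
Suppose that $H^k(M)\neq0$ for some pure degree $0<k<n$. Then $\bar\nu$ is absolutely continuous on $B_2$. Its density is positive on a set $P\subset B_2$ of positive measure. For almost every $x\in P$, the map $\omega\mapsto\bar\omega(x)$ is injective on $Z^l$ for every pure degree $l\geq1$.
\end{corollary}

\begin{proof}
Let $0<l<n$ be pure. For $\omega\in Z^l$ and $\omega'\in Z^{n-l}$, Proposition \ref{prop_product} gives
$$
\bar\omega\wedge\bar\omega'=\Big(\int_M\omega\wedge\omega'\Big)\,\bar\nu\qquad\text{on }B_2 ,
$$
and the left-hand side is integrable. All the assertions follow from Poincar\'e duality on $M$ and from $\bar\nu(B_2)\geq1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_coh}}

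Suppose first that $H^k(M)=0$ for all pure degrees $0<k<n$. Then we may take $\Phi(1)=1$, $\Phi([\omega_M])=[\vol]$, and $\Phi=0$ in the other degrees. By Lemma \ref{lem_finite}, this covers the case $\nu(G)<\infty$.

Otherwise, we set $\Phi(1)=1$ and $\Phi([\omega]):=[\bar\omega(x)]$ for $\omega\in Z^k$, where $x$ is a point of $P$. For almost every such $x$, point i is Corollary \ref{cor_inj}. A class in $H^{k+l}(\fg)$ is determined by its products with $E_0^{n-k-l}$. So point ii follows from Proposition \ref{prop_product}, again for almost every $x$.

Finally, if $k+l$ is pure and $w_k+w_l<w_{k+l}$, then $H^k(\fg)\cup H^l(\fg)=0$ for reasons of weight. The last assertion then follows from points i and ii. \qed

\begin{remark}
\label{rem_mixed}
When $k$ is not pure, we have $w_k+w_{n-k}>Q$, and Lemma \ref{lem_comp} does not apply to the pairing of degrees $k$ and $n-k$. Its proof would produce an error of order $\sigma\mathcal E_j^{(w_k+w_{n-k})/Q}$, while the main term has order $\mathcal E_j$. This is why we obtain no injectivity in those degrees.
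\end{remark}

\section{The fundamental group of the target}
\label{sec_pi1}

For a nilpotent Lie algebra $\fn$, we denote by $\gr\fn$ the stratified algebra associated with its lower central series. The corresponding Carnot group $N_\infty$ is the asymptotic cone of the simply connected group $N$ and of its lattices \cite{Pansu1983}. Our second main result involves no condition on weights.

\begin{theorem}
\label{thm_pi1}
Let $M$ be a closed, connected, oriented sub-Riemannian manifold modelled on a Carnot group $G$ of dimension $n\geq2$. Suppose that there is a quasiregular map $G\to M$. Then a finite index subgroup $\Gamma$ of $\pi_1(M)$ is a lattice in a simply connected nilpotent Lie group $N$, and there is a surjective morphism of graded Lie algebras
$$
\fg\longrightarrow\gr\fn .
$$
In particular, the $i$-th quotient of the lower central series of $\Gamma$ has rank at most $\dim\fg_i$ for every $i$.
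\end{theorem}

We prove virtual nilpotency in Section \ref{subsec_growth} and construct the morphism in Section \ref{subsec_cone}. We may assume that $\pi_1(M)$ is infinite. Then $\nu(G)=\infty$ by Lemma \ref{lem_finite}, and Section \ref{subsec_rescale} applies.

\subsection{Polynomial growth}
\label{subsec_growth}

We equip $\tilde M$ with the lift of a Riemannian metric whose volume is $\mu$, and write ${\rm Per}$ for the perimeter. Fix $\psi\in C_c^\infty(B_3)$ with $0\le\psi\le1$ and $\psi=1$ on $B_1$. For a regular value $r\in(0,1)$ of $\psi$, let
$$
u_r:=\deg(\tilde h_j,\{\psi>r\},\cdot) .
$$
This is an integer-valued function on $\tilde M$. Its total variation $\|Du_r\|$ is at most the area of the restriction of $\tilde h_j$ to $\{\psi=r\}$. The coarea formula, Proposition \ref{prop_h} applied to $(n-1)$-forms, and Lemma \ref{lem_int} give
$$
\int_0^1\|Du_r\|\,dr\le C\sum_i\int_{B_3}\lambda^{\upsilon_i-Q}\le C\mathcal E_j^{1-1/Q} .
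$$
On the other hand, for large $j$,
$$
\int_0^1\!\!\int_{\tilde M}u_r\,d\mu\,dr=\int\psi\,h_j^*\omega_M\geq\frac{\mathcal E_j}2 .
$$
Hence one of the sets $A=\{u_r\geq i\}$, with $i\geq1$, has positive measure and satisfies ${\rm Per}(A)\le C\mathcal E_j^{-1/Q}\mu(A)$. Moreover, $\mu(A)\le\int_{B_3}|h_j^*\omega_M|\le C\mathcal E_j$.

Fix a bounded fundamental domain $\cD\subset\tilde M$ and a finite generating set of $\pi_1(M)$. Let $\Omega$ be the set of $\gamma\in\pi_1(M)$ with $\mu(A\cap\gamma\cD)>1/2$. We apply the relative isoperimetric inequality on the translates of a bounded connected smooth domain containing $\cD$ and its translates by the generators. This yields
$$
|\partial\Omega|+\big||\Omega|-\mu(A)\big|\le C\,{\rm Per}(A),
$$
where $\partial\Omega$ is the edge boundary in the Cayley graph. So, for large $j$,
$$
0<|\Omega|\le C\mathcal E_j,\qquad|\partial\Omega|\le C\mathcal E_j^{-1/Q}|\Omega| .
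$$

Let $V$ be the growth function of $\pi_1(M)$. By the inequality of T. Coulhon and L. Saloff-Coste \cite{CSC}, $V(r)\geq2|\Omega|$ implies $|\Omega|\le Cr|\partial\Omega|$. Therefore $V(c\mathcal E_j^{1/Q})\le C\mathcal E_j$. In other words, $V(r)\le Cr^Q$ for an unbounded set of radii. Gromov's theorem \cite{Gromov}, in the form given in \cite{DW}, shows that $\pi_1(M)$ is virtually nilpotent.

\subsection{The asymptotic cone}
\label{subsec_cone}

The map $f$ lifts to a quasiregular map into any finite cover of $M$. So we may assume that $\Gamma=\pi_1(M)$ is a lattice in a non-trivial simply connected nilpotent Lie group $N$. We choose the sequence $f_j$ for this cover.

Since $N$ is contractible, there is a smooth $\Gamma$-equivariant map $\Psi:\tilde M\to N$. It is Lipschitz for a left-invariant Riemannian distance $d_N$. For $\xi\in\Hom(N,\bR)$, the form $d(\xi\circ\Psi)$ descends to a form $\omega^\xi$ on $M$. The map $\xi\mapsto[\omega^\xi]$ is an isomorphism onto $H^1(M)$, and we take these forms as the space $Z^1$ of Section \ref{subsec_limit}.

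\subsubsection{The blow-down}

We identify $N$ and $N_\infty$ with the vector space $\gr\fn$, using exponential coordinates and a splitting of the lower central series. Then $\Hom(N,\bR)=\Hom(N_\infty,\bR)$ is the dual of the first layer. By Pansu's theorem \cite{Pansu1983}, there is a Carnot-Carath\'eodory distance $d_\infty$ on $N_\infty$ such that
\begin{equation}
\label{eq_cone}
L^{-1}d_N(\delta_Lp,\delta_Lp')\longrightarrow d_\infty(p,p')\qquad\text{as }L\to\infty ,
\end{equation}
locally uniformly, and $d_\infty(1,p)\le Cd_N(1,p)+C$.

Put $L_j=\mathcal E_j^{1/Q}$ and $u_j=\Psi\circ\tilde f_j$. Let $m_j$ be the maximal function of $L_j^{-1}g_j1_{B_{20}}$. The sequence $m_j$ is bounded in $L^Q$. The Poincar\'e inequality gives the pointwise estimate \cite[Section 3]{HK}
\begin{equation}
\label{eq_haj}
L_j^{-1}d_N(u_j(x),u_j(y))\le C\,d(x,y)\big(m_j(x)+m_j(y)\big),\qquad x,y\in B_3 .
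\end{equation}
After a left translation in $N$, we may assume that $u_j$ takes the value $1$ at a point of $B_3$ where $m_j\le C$.

For each $p$, the functions $L_j^{-1}d_N(u_j,\delta_{L_j}p)$ are then bounded in the horizontal Sobolev space $W^{1,Q}(B_3)$. By the Rellich theorem \cite[Section 8]{HK} and a diagonal argument, a subsequence converges almost everywhere for all $p$ in a countable dense set. In view of \eqref{eq_cone}, the maps $\delta_{1/L_j}\circ u_j$ converge almost everywhere to a map $u:B_3\to N_\infty$.

By Mazur's lemma, convex combinations of the tails of a subsequence of $(m_j)$ converge almost everywhere to some $m\in L^Q$. So \eqref{eq_haj} passes to the limit. For $x,y$ outside a null set,
$$
d_\infty(u(x),u(y))\le C\,d(x,y)\big(m(x)+m(y)\big).
$$

\subsubsection{Its differential}

Up to a null set, $u$ is Lipschitz on each of the sets $\{m\le t\}$. Pansu's differentiability theorem \cite{Pansu1989} holds for Lipschitz maps defined on measurable subsets \cite{Magnani}. So at almost every $x\in B_3$, the map $u$ has an approximate differential $Du(x):\fg\to\gr\fn$, which is a morphism of graded Lie algebras.

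Let $\xi\in\Hom(N,\bR)$. The functions $L_j^{-1}\xi\circ u_j$ are bounded in $W^{1,Q}(B_3)$ and converge almost everywhere to $\xi\circ u$, hence also in $L^1$. Up to additive constants, they differ from $L_j^{-1}\xi\circ\Psi\circ\tilde h_j$ by $O(1/L_j)$. The horizontal differential of this last function is the Rumin form $(\omega^\xi)_j$. Therefore $\overline{\omega^\xi}$ is the weak horizontal differential of $\xi\circ u$. The weak and approximate differentials of a Sobolev function agree almost everywhere, so
$$
\overline{\omega^\xi}(x)=\xi\circ Du(x)\qquad\text{for almost every }x\in B_3 .
$$

The degree $1$ is pure and $H^1(M)\neq0$. By Corollary \ref{cor_inj}, the map $\xi\mapsto\xi\circ Du(x)$ is injective for $x$ in a set of positive measure. For such $x$, the image of $Du(x)$ contains the first layer of $\gr\fn$. This layer generates $\gr\fn$, so $Du(x)$ is surjective. This completes the proof of Theorem \ref{thm_pi1}. \qed

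\begin{corollary}
Under the hypotheses of Theorem \ref{thm_pi1}, suppose that $M$ is aspherical. Then the asymptotic cone of $\pi_1(M)$ is isomorphic to $G$, and $b_k(M)\le\operatorname{rank}E_0^k$ for every $k$.
\end{corollary}

\begin{proof}
A finite cover of $M$ is homotopy equivalent to $\Gamma\backslash N$. So $\dim N=n$, and the surjection $\fg\to\gr\fn$ is an isomorphism. By transfer and Nomizu's theorem \cite{Nomizu}, $b_k(M)\le\dim H^k(\fn)$. The bracket of $\gr\fn$ is a limit of brackets isomorphic to that of $\fn$. Lower semicontinuity of the rank then gives $\dim H^k(\fn)\le\dim H^k(\gr\fn)$.
\end{proof}

\section{Quasiregular maps from the Engel group}
\label{sec_engel}

We end with the smallest group of step 3. Its degree 2 is not pure, but the two theorems still give the Betti bound in all degrees, and they leave only two possibilities for the fundamental group.

\subsection{The weights}

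The Engel algebra has the non-trivial brackets $[X_1,X_2]=X_3$ and $[X_1,X_3]=X_4$. Its Rumin forms, computed in \cite[Section 5]{FT}, are spanned by
\begin{align*}
k=1&:\quad\theta^1,\ \theta^2\quad(\text{weight }1),\\
k=2&:\quad\theta^{2,3}\quad(\text{weight }3),\qquad\theta^{1,4}\quad(\text{weight }4),\\
k=3&:\quad\theta^{1,3,4},\ \theta^{2,3,4}\quad(\text{weight }6),
\end{align*}
together with $1$ and $\vol$. The manifolds modelled on this group are the Engel manifolds. They are plentiful, since every parallelisable 4-manifold carries an Engel structure \cite{Vogel}.

\subsection{The possible targets}

\begin{corollary}
Let $M$ be a closed, connected, oriented Engel manifold which receives a quasiregular map from the Engel group. Then
$$
b_k(M)\le2\quad\text{for }k=1,2,3,\qquad H^1(M)\cup H^1(M)=0,\qquad H^1(M)\cup H^2(M)=0 .
$$
Moreover, a finite index subgroup of $\pi_1(M)$ is either infinite cyclic or a lattice in the Engel group.
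\end{corollary}

\begin{proof}
Theorem \ref{thm_coh} gives $b_1=b_3\le2$. The characteristic line field of the Engel structure forces the Euler characteristic to vanish. Hence $b_2=2b_1-2\le2$, and $b_1\geq1$.

Since $w_1+w_2=5<6=w_3$, Theorem \ref{thm_coh} also gives $H^1(M)\cup H^2(M)=0$. A product of two classes of degree one therefore pairs trivially with $H^2(M)$, and so it vanishes.

These conclusions also hold for the finite cover $M'$ with fundamental group $\Gamma$ given by Theorem \ref{thm_pi1}. A nilpotent Lie algebra of dimension at most four is isomorphic to its graded algebra. So $\fn$ is a non-zero quotient of the Engel algebra: it is $\bR$, $\bR^2$, the Heisenberg algebra, or the Engel algebra. Recall that $H^2(\Gamma)\to H^2(M')$ is injective.

If $\Gamma=\bZ^2$, this injectivity contradicts $H^1(M')\cup H^1(M')=0$. If $\Gamma$ is a Heisenberg lattice, then $b_1(M')=2$ and $b_2(M')=2=b_2(\Gamma)$, so $H^2(M')=H^2(\Gamma)$. The intersection form of $M'$ would then factor through $H^4(\Gamma)=0$, which contradicts Poincar\'e duality.
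\end{proof}

Lattices in the Engel group do occur, for the compact quotients of the group. We do not know whether the cyclic case occurs.

\begin{thebibliography}{GNWX}

\bibitem[AY]{AY} G. Antonelli and R. Young, \emph{Ergodic maps and the cohomology of nilpotent Lie groups}, arXiv preprint (2024).

\bibitem[BFTT]{BFTT} A. Baldi, B. Franchi, N. Tchou and M. C. Tesi, \emph{Compensated compactness for differential forms in Carnot groups and applications}, Adv. Math. 223 (2010).

\bibitem[BH]{BH} M. Bonk and J. Heinonen, \emph{Quasiregular mappings and cohomology}, Acta Math. 186 (2001).

\bibitem[CSC]{CSC} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem[DW]{DW} L. van den Dries and A. J. Wilkie, \emph{Gromov's theorem on groups of polynomial growth and elementary logic}, J. Algebra 89 (1984).

\bibitem[FLT]{FLT} K. F\"assler, A. Lukyanenko and J. T. Tyson, \emph{Heisenberg quasiregular ellipticity}, arXiv:1610.07665.

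\bibitem[FT]{FT} V. Fischer and F. Tripaldi, \emph{An alternative construction of the Rumin complex on homogeneous nilpotent Lie groups}, arXiv preprint (2022).

\bibitem[Gr]{Gromov} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem[GNWX]{GNWX} C.-Y. Guo, S. Nicolussi Golo, M. Williams and Y. Xuan, \emph{Quasiregular mappings between equiregular subRiemannian manifolds}, arXiv:1505.00891.

\bibitem[GW]{GW} C.-Y. Guo and M. Williams, \emph{Geometric function theory: the art of pullback factorization}, arXiv:1611.02478.

\bibitem[HK]{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem[HP]{HP} S. Heikkil\"a and P. Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, arXiv:2302.11440.

\bibitem[HKST]{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J. T. Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.

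\bibitem[KMX]{KMX} B. Kleiner, S. M\"uller and X. Xie, \emph{Pansu pullback and exterior differentiation for Sobolev maps on Carnot groups}, arXiv:2007.06694.

\bibitem[LDP]{LDP} E. Le Donne and P. Pankka, \emph{Closed BLD-elliptic manifolds have virtually Abelian fundamental groups}, arXiv:1312.1308.

\bibitem[Ma]{Magnani} V. Magnani, \emph{Differentiability and area formula on stratified Lie groups}, Houston J. Math. 27 (2001).

\bibitem[MP]{MP} F. Manin and E. Prywes, \emph{On elliptic and quasiregularly elliptic manifolds}, arXiv:2410.19121.

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: basic properties}, Acta Math. 155 (1985).

\bibitem[No]{Nomizu} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. 59 (1954).

\bibitem[Pa83]{Pansu1983} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).

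\bibitem[Pa89]{Pansu1989} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[PT]{PT} P. Pansu and F. Tripaldi, \emph{Higher degree obstructions to quasiconformal equivalence}, arXiv:2607.11331.

\bibitem[Pr]{Prywes} E. Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. 189 (2019).

\bibitem[Ru94]{Rumin1994} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem[Ru99]{Rumin1999} M. Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov-Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999).

\bibitem[VSC]{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

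\bibitem[Vo]{Vogel} T. Vogel, \emph{Existence of Engel structures}, Ann. of Math. 169 (2009).

\end{thebibliography}

\end{document}
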